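\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\EE{{\bf E}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\dom}{\mathop{\rm dom}}
\newcommand{\opt}{\mathop{\rm opt}}
\newcommand{\dD}{d^{\varDelta}}

\title{Steepest descent and oracle complexity\\ on oriented modular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case number of iterations of the steepest descent
algorithm for L-convex functions on arbitrary oriented modular graphs.
If the initial vertex has $l_\infty$-distance $m$ from the set of minimizers,
then the algorithm makes at most $m(m+1)$ updates, and this bound is attained
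for every $m$. Hirai's bound $m+2$ requires the graph to be well-oriented;
in that case we show that the best bound is $m+1$.
Both results follow from a proximity theorem, which also gives the exact length
of every run and needs no finiteness assumption on the graph.
We then study the cost of one iteration in the value-oracle model.
We show that minimizing a $k$-submodular function in $n$ variables requires
$k^{\Omega(n)}$ queries for every $k\geq 3$.
In contrast, integer-valued submodular functions on products of arbitrary
finite lattices can be minimized in oracle-polynomial time.
\end{abstract}

\section{Introduction}
One of the basic algorithms of {\em Discrete Convex Analysis}~\cite{MurotaBook}
is the {\em steepest descent algorithm (SDA)} for L$^\natural$-convex functions
on $\ZZ^n$. It moves from the current point $x$ to a best point of the two
cubes $x\pm\{0,1\}^n$, which is found by submodular function minimization.
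Its efficiency rests on two facts. The number of iterations is at most twice
the $l_\infty$-distance to the set of minimizers, and is even known
exactly~\cite{KS09,MS14}. Each iteration takes polynomially many evaluations
of the function~\cite{GLS}.

In his solution of the minimum 0-extension problem, Hirai~\cite{H16} extended
L$^\natural$-convexity and SDA to {\em oriented modular graphs}. There the two
cubes are replaced by two {\em modular semilattices}. He asked whether the
iteration bound has a counterpart in this generality. A partial answer is the
bound $m+2$ of \cite[Theorem 4.7]{H18}, where $m$ is the distance from the
initial vertex to the minimizers in an $l_\infty$-type metric $\dD$.
That theorem assumes that the graph is {\em well-oriented}, which excludes even
$\ZZ^n$ with its usual order. It also assumes that the graph is locally finite
or that the function has a discrete image.
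For other graphs, the known bounds concern modified algorithms:
one can run SDA on the barycentric subdivision \cite[Remark 4.8]{H18},
or use the $\diamond$-SDA of Dvorak and Kolmogorov~\cite{DK}.
We know of no earlier bound in terms of $m$ for SDA itself on a general
oriented modular graph.

The second fact has also lacked a counterpart.
Submodular functions on a product of finite modular semilattices can be
minimized efficiently when they are given as sums of terms of bounded
arity~\cite{H16,TZ}. The value-oracle case is left open in
\cite[Section 3.1.4]{H18}. It contains the question of Huber and
Kolmogorov~\cite{HK} on $k$-submodular functions, for which algorithms are
known when $k\leq 2$~\cite{FI,GLS,Qi}.
A closely related question, raised by Cohen, Cooper, Jeavons, and
Krokhin~\cite{CCJK}, asks for an oracle algorithm on products of an arbitrary
finite lattice. Beyond distributive lattices, algorithms have been obtained for
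the lattices produced by the constructions of Krokhin and Larose~\cite{KL}.
For diamonds, Kuivinen~\cite{Kuivinen} gave a pseudo-polynomial algorithm, and
Fujishige, Kir\'aly, Makino, Takazawa, and Tanigawa~\cite{FKMTT} a polynomial one.

The present article settles both issues in the following sense.
\begin{description}
\item[{\rm (i)}] On every oriented modular graph SDA makes at most $m(m+1)$
updates. For every $m$, a weighted sum of distance functions attains this
number. Thus no linear bound holds in general. On well-oriented graphs the
optimal bound is $m+1$.
\item[{\rm (ii)}] A sequence of locally optimal upward and downward moves ends
at a best vertex among all those reachable with the same pattern of directions.
This determines the length of each run. It also shows that $2m$ moves always
suffice if the directions are forced to alternate.
\item[{\rm (iii)}] The local problem is not tractable in the oracle model:
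for $k\geq 3$, $k$-submodular function minimization needs exponentially many
queries. It is solvable in weakly polynomial time on products of finite
lattices, whether modular or not.
\end{description}

Section~\ref{sec:pre} collects the definitions and the known results that we use.
Section~\ref{sec:SDA} presents (i) and (ii), and Section~\ref{sec:oracle}
presents (iii). The proofs are given in Section~\ref{sec:proofs}.
Statement numbers in \cite{H18} refer to its arXiv version of October 2016.

\section{Preliminaries}\label{sec:pre}
\subsection{Oriented modular graphs}
Graphs are connected and may be infinite. Let $d$ be the path metric, and let
$I(x,y):=\{z\mid d(x,z)+d(z,y)=d(x,y)\}$.
A {\em median} of $x,y,z$ is a vertex of $I(x,y)\cap I(y,z)\cap I(z,x)$.
A graph is {\em modular} if every triple has a median.
A nonempty vertex set $C$ is {\em convex} if $I(x,y)\subseteq C$ for all $x,y\in C$.

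An {\em oriented modular graph} $\varGamma$ is a modular graph whose edges are
oriented so that opposite edges of each 4-cycle point in the same direction.
It is the Hasse diagram of a partial order $\preceq$.
We write $x\sqsubseteq y$ if $x\preceq y$ and the order interval $[x,y]$ is a
complemented modular lattice. If $\sqsubseteq$ and $\preceq$ coincide, then
$\varGamma$ is {\em well-oriented}. For a vertex set $X$, let
\[
X^+:=\{y\mid x\sqsubseteq y \mbox{ for some } x\in X\},\qquad
X^-:=\{y\mid y\sqsubseteq x \mbox{ for some } x\in X\}.
\]
For a {\em word} $w=\sigma_1\cdots\sigma_k$ in the signs $+,-$, let
$X^w:=(\cdots(X^{\sigma_1})^{\sigma_2}\cdots)^{\sigma_k}$.
We abbreviate $\{x\}^w$ to $x^w$. Thus $x^+$ and $x^-$ are the sets
${\cal F}'_x$ and ${\cal I}'_x$ of \cite{H18}.
Clearly $X^w\subseteq X^{w'}$ if $w$ is a subsequence of $w'$.
The vertices of $x^+\cup x^-$ other than $x$ are the
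{\em $\varDelta'$-neighbors} of $x$.

Join two vertices whenever they lie in a common interval $[p,q]$ with
$p\sqsubseteq q$, and let $\dD$ be the path metric of the resulting graph.
On $\ZZ^n$ this is the $l_\infty$-metric.
Let $B_k(x):=\{y\mid \dD(x,y)\leq k\}$.
The distance between two sets is the minimum distance between their members.

We use the following facts from \cite{CCHO,H16}; see
\cite[Section 2.3, Lemma 6.7]{H18}.
\begin{description}
\item[G1:] If $x\preceq y$, then $I(x,y)=[x,y]$, and this is a modular lattice.
If $x\sqsubseteq y$ and $x\preceq x'\preceq y'\preceq y$, then $x'\sqsubseteq y'$.
\item[G2:] The sets $x^+$, $x^-$, and ${\cal F}_x:=\{y\mid x\preceq y\}$ are convex.
The set $x^+$, and the set $x^-$ with the reversed order, are modular semilattices.
\item[G3:] For a convex set $C$ and a vertex $y$ there is $p\in C$, the
{\em gate} of $y$ in $C$, such that $p\in I(c,y)$ for all $c\in C$.
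Finitely many pairwise intersecting convex sets have a common vertex.
\item[G4:] The covering graph $\varGamma^*$ of the set
$\{[p,q]\mid p\sqsubseteq q\}$, ordered by inclusion, is modular.
In it, $[p,q]$ and $[p',q']$ are $d(p,p')+d(q,q')$ edges apart.
\end{description}
The second part of G3 is the usual Helly property, obtained from medians by
induction. In a product of oriented modular graphs, $\sqsubseteq$ is determined
componentwise \cite[Lemma 2.15]{H18}.

\subsection{Submodular and L-convex functions}
A meet-semilattice is {\em modular} if its covering graph is modular.
Let ${\cal L}$ be one, with rank function $r$, and let $p,q\in{\cal L}$.
The interval $I(p,q)$ consists of the existing joins $a\vee b$ with
$a\in[p\wedge q,p]$ and $b\in[p\wedge q,q]$. Each $u\in I(p,q)$ equals
$(u\wedge p)\vee(u\wedge q)$. For all but finitely many $t\in[0,1]$, the function
\[
u\mapsto (1-t)\,r(u\wedge p)+t\,r(u\wedge q)
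\]
has a unique maximizer on $I(p,q)$ \cite[Lemmas 2.15 and 3.1]{H16}.
Choosing $t$ uniformly at random makes this maximizer a random element $U$ with
finite support, the {\em fractional join} of $p$ and $q$.
A function $f:{\cal L}\to\overline\RR:=\RR\cup\{\infty\}$ is {\em submodular} if
\begin{equation}\label{eqn:submo}
f(p)+f(q)\geq f(p\wedge q)+\EE f(U)\qquad(p,q\in{\cal L}).
\end{equation}
This is the definition in \cite[Section 3.1.1]{H18}, with the normal cones
parametrized by $t$. If $p\vee q$ exists, then $U=p\vee q$.
Considering $0<t<1$, and then small $t>0$, we see:
\begin{description}
\item[J:] Every element in the support of $U$ is maximal in $I(p,q)$, and one
of these elements is above $p$.
\end{description}

For a vertex $v$ of $\varGamma$, the members of $\varGamma^*$ containing $v$
form a modular semilattice ${\cal I}^*_v$ under inclusion.
For $g:\varGamma\to\overline\RR$, let $g^*([p,q]):=(g(p)+g(q))/2$ and
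$\dom g:=\{x\mid g(x)<\infty\}$.
The function $g$ is {\em L-convex} if $\dom g$ is connected under the
$\varDelta'$-neighbor relation and $g^*$ is submodular on every ${\cal I}^*_v$.
Reversing the orientation of $\varGamma$ preserves L-convexity and exchanges
$+$ and $-$. Let $\opt g$ be the set of minimizers of $g$.
Let $[X]$ be the function that is $0$ on $X$ and $\infty$ elsewhere.

We use \cite[Proposition 3.1, Lemma 4.1, Theorem 4.3, Proposition 4.4]{H18}
in the following form.
\begin{description}
\item[L1:] Positive combinations and direct sums of L-convex functions are L-convex.
\item[L2:] The metric $d$ is L-convex on $\varGamma\times\varGamma$, and is
submodular on ${\cal L}\times{\cal L}$ for a modular semilattice ${\cal L}$.
Hence $d(y,\cdot)$ is L-convex on $\varGamma$, respectively submodular on
${\cal L}$, for each $y$.
\item[L3:] An L-convex function is submodular on $x^+$ and on $x^-$ for each $x$.
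\end{description}

\section{Steepest descent algorithm}\label{sec:SDA}
In this section $g$ is an L-convex function on an arbitrary oriented modular
graph $\varGamma$. We first describe how minimizers move when a convex
constraint is relaxed (Theorem~\ref{thm:prox}). From this we derive the exact
length of a run of SDA (Theorem~\ref{thm:word}) and the optimal iteration bound
(Theorem~\ref{thm:bound}), which is our main result.

\subsection{Optimality and proximity}
The following criterion is \cite[Theorem 4.6]{H18} without the assumption that
$\varGamma$ is locally finite or that $g$ has a discrete image.
\begin{Thm}\label{thm:opt}
If $x\in\dom g$ minimizes $g$ over $x^+\cup x^-$, then $x\in\opt g$.
\end{Thm}

\begin{Thm}\label{thm:prox}
Let $C$ be a convex set that meets $\dom g$.
\begin{description}
\item[{\rm (1)}] Let $z$ minimize $g$ over $C$. Then
$\inf_{C^w}g=\inf_{z^w}g$ for every word $w$. If $\opt g\neq\emptyset$, then
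$\dD(z,\opt g)=\dD(C,\opt g)$.
\item[{\rm (2)}] For every $y\in\opt g$,
\[
\inf_C g=\inf\{g(z)\mid z\in C,\ \dD(z,y)=\dD(C,y)\}.
\]
\end{description}
\end{Thm}

\subsection{Iteration bound}
SDA starts at $x_0\in\dom g$. Given $x_{i-1}$, it chooses any minimizer of $g$
over $x_{i-1}^+\cup x_{i-1}^-$. If this vertex is strictly better than
$x_{i-1}$, it becomes $x_i$; otherwise the algorithm stops.
As usual, we suppose that the local minimizers called for exist.
Let $N$ be the number of updates.

A sequence $x_0,\ldots,x_k$ in $\dom g$ is {\em greedy with word}
$\sigma_1\cdots\sigma_k$ if each $x_i$ minimizes $g$ over $x_{i-1}^{\sigma_i}$.
Here $x_i=x_{i-1}$ is allowed. Every run of SDA is greedy, with $\sigma_i$ the
direction of the $i$th update.

\begin{Thm}\label{thm:word}
If $x_0,\ldots,x_k$ is greedy with word $w$, then $x_k$ minimizes $g$ over $x_0^w$.
In particular, a run of SDA with directions $\sigma_1,\sigma_2,\ldots$ stops
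exactly at the first $k$ for which $x_0^{\sigma_1\cdots\sigma_k}$ meets $\opt g$.
\end{Thm}

\begin{Thm}\label{thm:bound}
Suppose that $\opt g\neq\emptyset$, and let $m:=\dD(x_0,\opt g)$.
\begin{description}
\item[{\rm (1)}] $m\leq N\leq m(m+1)$.
\item[{\rm (2)}] For every $m\geq1$ there is an instance on a finite graph, with
$g$ a weighted sum of distance functions, in which $N=m(m+1)$ however ties are broken.
\item[{\rm (3)}] If $\varGamma$ is well-oriented, then $N\leq m+1$.
If moreover $x_0$ minimizes $g$ over $x_0^+$ or over $x_0^-$, then $N=m$.
\end{description}
\end{Thm}
The last sentence of (3) is the equality case of \cite[Theorem 4.7]{H18}.
The bound $m+1$ is best possible as well.
\begin{Ex}
Orient the path $\ZZ$ so that the even integers are maximal.
Then $\ZZ^2$ is well-oriented. For $m\geq1$, let
$g(y):=2|y_1-1|+|y_2-m-1|$ and $x_0:=(0,1)$, so that $\dD(x_0,\opt g)=m$.
SDA first moves to $(1,1)$, and then needs $m$ further updates.
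\end{Ex}

The quadratic behavior is caused by always choosing the steeper direction.
\begin{Cor}\label{cor:alt}
With $m$ as above, every greedy sequence from $x_0$ with word $(+-)^m$ ends in $\opt g$.
\end{Cor}
Indeed, $B_m(x_0)\subseteq x_0^{(+-)^m}$, so Theorem~\ref{thm:word} applies.
No algorithm that moves between $\varDelta'$-neighbors has a better guarantee,
since in $\ZZ^2$ with the usual order $2m$ moves are needed to go from $(0,0)$
to $(m,-m)$. A linear bound was obtained earlier for $\diamond$-SDA~\cite{DK};
Corollary~\ref{cor:alt} gives one using only the two local problems of SDA.

\section{Oracle complexity}\label{sec:oracle}
On a product of graphs, one iteration of SDA minimizes submodular functions on
products of modular semilattices. In this section we assume that the function
is accessible only through its values. We give an exponential lower bound
(Theorem~\ref{thm:lower}) and a polynomial algorithm for lattices
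(Theorem~\ref{thm:lattice}).

\subsection{$k$-submodular functions}
Let ${\cal S}_k$ be the semilattice consisting of $0$ and $k$ atoms.
For $x,y\in{\cal S}_k^n$, let $(x\sqcup y)_i$ be $x_i\vee y_i$ if this join
exists, and $0$ otherwise. A function $f$ on ${\cal S}_k^n$ is
{\em $k$-submodular}~\cite{HK} if $f(x)+f(y)\geq f(x\wedge y)+f(x\sqcup y)$
for all $x,y$. This is equivalent to (\ref{eqn:submo}) \cite[Theorem 3.12]{H18}.

\begin{Thm}\label{thm:lower}
Let ${\cal L}$ be a finite modular semilattice having a random element $Z$ with
\begin{equation}\label{eqn:hard}
\EE\, r(t\wedge Z)<\tfrac12\,\EE\, r(Z)\qquad(t\in{\cal L}).
\end{equation}
Then there is $c>1$ with the following property.
Suppose that a randomized algorithm finds, with probability at least $2/3$,
a minimizer of every submodular $f:{\cal L}^n\to\ZZ$ with
$|f|\leq n\max_{\cal L}r$. Then it makes at least $\frac23c^n-2$ queries in the
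worst case. For ${\cal L}={\cal S}_k$ with $k\geq3$, one can take
$c=k/(2\sqrt{k-1})$.
\end{Thm}
Hence the query complexity of $k$-submodular function minimization is
$k^{\Theta(n)}$ for $k\geq3$. The proof hides a random point behind a threshold,
a familiar method for oracle lower bounds; see \cite{SF}, and \cite{ITY} for
$k$-submodular maximization.

\subsection{Submodular functions on lattices}
On a lattice, modular or not, submodularity means
$f(x)+f(y)\geq f(x\wedge y)+f(x\vee y)$.
\begin{Thm}\label{thm:lattice}
Let ${\cal L}_1,\ldots,{\cal L}_n$ be explicitly given finite lattices.
Let $f:{\cal L}_1\times\cdots\times{\cal L}_n\to\ZZ$ be submodular and given by
a value oracle, together with a bound $M\geq\max|f|$.
A minimizer of $f$ can be found deterministically in oracle time polynomial in
$\sum_i|{\cal L}_i|$ and $\log(M+1)$.
\end{Thm}
For ${\cal L}_i=\{0,1\}$, our method reduces to the classical combination of the
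greedy algorithm and the ellipsoid method~\cite{GLS,Lovasz}.
The ellipsoid method also underlies the algorithms for diamonds
\cite{FKMTT,Kuivinen}. The new step is a separation procedure valid for all
lattices. Its chains are modeled on Harder--Narasimhan filtrations~\cite{HN}
and principal partitions~\cite{FujiBook}.

\begin{Rem}
Theorems~\ref{thm:bound} and \ref{thm:lattice} make SDA oracle-polynomial for
integer-valued L-convex functions on products of finite modular lattices.
By Theorem~\ref{thm:lower}, no such algorithm exists on products of stars with
three leaves, all above the center.
We do not obtain a strongly polynomial version of Theorem~\ref{thm:lattice},
nor a classification of all oracle-tractable modular semilattices.
\end{Rem}

\section{Proofs}\label{sec:proofs}
\subsection{Section~\ref{sec:SDA}}
We begin with the geometry of the sets $C^w$. Let $W_k$ be the set of words
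obtained by concatenating $k$ blocks, each equal to $+-$ or $-+$.

\begin{Lem}\label{lem:geom}
Let $C$ be convex and let $x$ be a vertex.
\begin{description}
\item[{\rm (1)}] If $y\in C^+$, then the gate $p$ of $y$ in $C$ satisfies $p\sqsubseteq y$.
\item[{\rm (2)}] $C^w$ is convex for every word $w$.
\item[{\rm (3)}] $B_k(x)=\bigcap_{w\in W_k}x^w$. In particular, $B_k(x)$ is convex.
\item[{\rm (4)}] ${\cal F}_x^-\cap B_k(x)\subseteq x^{w}$ for the word $w$
consisting of $k$ signs $+$ followed by one $-$.
\end{description}
\end{Lem}
\begin{proof}
(1). Take $c\in C$ with $c\sqsubseteq y$. Then $p\in I(c,y)=[c,y]$, and G1 applies.

(2). By symmetry and induction it suffices to treat $C^+$.
Let $p\sqsubseteq q$ and $p'\sqsubseteq q'$ with $p,p'\in C$, and let
$y\in I(q,q')$. Take a median $[a,b]$ of $[p,q]$, $[p',q']$, $[y,y]$ in
$\varGamma^*$. By G4 and the triangle inequality, $a$ is a median of $p,p',y$
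and $b$ is a median of $q,q',y$. So $a\in C$. Also $b=y$, because $y\in I(q,q')$.
Thus $y\in C^+$.

(3). By G1 we have $B_1(x)\subseteq x^{+-}\cap x^{-+}$. Conversely, suppose that
$p\sqsubseteq x,y$ and $x,y\sqsubseteq q$. A median $q'$ of $x,y,q$ is above $x$
and $y$ by G1, and lies in $I(x,y)\subseteq p^+$. Hence $x,y\in[p,q']$ with
$p\sqsubseteq q'$. This proves the case $k=1$, and the inclusion $\subseteq$
for all $k$. Now let $y\in x^w$ for all $w\in W_k$. The relations
$y\in c^{+-}$ and $y\in c^{-+}$ are symmetric in $c$ and $y$. Therefore the
convex sets $y^{+-}$, $y^{-+}$, and $x^w$ $(w\in W_{k-1})$ pairwise intersect.
By G3 and induction, $B_1(y)$ meets $B_{k-1}(x)$.

(4). For a convex set $D\ni x$ we have
\[
{\cal F}_x\cap D^-\subseteq D,\qquad
{\cal F}_x\cap D^+\subseteq({\cal F}_x\cap D)^+.
\]
Indeed, $x\preceq v\sqsubseteq c\in D$ implies $v\in I(x,c)\subseteq D$.
The second inclusion follows from (1), as the gate of $v\in{\cal F}_x$ in $D$
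lies in $I(x,v)=[x,v]$.
Since $B_k(x)\subseteq x^{(+-)^k}$, these inclusions show that every vertex of
${\cal F}_x\cap B_k(x)$ is reached from $x$ by $k$ signs $+$.
Now let $z\in B_k(x)$ and $z\sqsubseteq v\in{\cal F}_x$. A median $v'$ of
$x,z,v$ satisfies $z\sqsubseteq v'$ and $v'\in{\cal F}_x\cap B_k(x)$,
by G1 and (3). The claim follows.
\end{proof}

Next we write out the two forms of the submodular inequality that we need.
In both, the finitely many coefficients $\lambda_i$ are positive and sum to $1$.
The coefficients and the vertices do not depend on $g$.
\begin{Lem}\label{lem:ineq}
Let $g$ be L-convex.
\begin{description}
\item[{\rm (1)}] If $z,u\sqsubseteq v$, then
$g(z)+g(u)\geq g(t)+\sum_i\lambda_ig(c_i)$. Here $t\in I(z,u)\cap z^+$, each
$c_i$ is a minimal element of $I(z,u)$, and $c_1\preceq z$.
\item[{\rm (2)}] If $z\sqsubseteq v\sqsubseteq u$ and $v\in\dom g$, then
$g(z)+g(u)\geq\sum_i\lambda_i(g(a_i)+g(b_i))$. Here $a_1=z$, and each
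$[a_i,b_i]$ is inclusion-wise maximal in
\[
{\cal J}:=\{[a,b]\mid z\preceq a\preceq v\preceq b\preceq u,\ a\sqsubseteq b\}.
\]
\item[{\rm (3)}] $g+[I(x,y)]$ is L-convex whenever $x\in\dom g$.
\end{description}
\end{Lem}
\begin{proof}
For (1), apply L3 and J to $z,u$ in $v^-$, whose order is reversed.
Their meet $t$ in this semilattice lies in $[z,v]\subseteq z^+$.
For (2), apply (\ref{eqn:submo}) and J to $g^*$ and the pair $[z,v]$, $[v,u]$
in ${\cal I}^*_v$. Their meet is $[v,v]$, and their metric interval is ${\cal J}$.

For (3), $I(x,y)$ is the set of minimizers of the L-convex function
$h:=d(x,\cdot)+d(y,\cdot)$. So $[I(x,y)]^*$ is the indicator function of the
set of minimizers of $h^*$. By (\ref{eqn:submo}) for $h^*$, this indicator
function is submodular on each ${\cal I}^*_v$. As $I(x,y)$ is connected,
$[I(x,y)]$ is L-convex, and L1 applies.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:opt}}
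The theorem is the case $s=0$ of the following lemma.
\begin{Lem}\label{lem:slope}
Let $x\in\dom g$, $y\in\varGamma$, and $s\in\RR$. Suppose that
$g(u)\geq g(x)+s\,d(x,u)$ for every $\varDelta'$-neighbor $u$ of $x$ in $I(x,y)$.
Then $g(y)\geq g(x)+s\,d(x,y)$.
\end{Lem}
\begin{proof}
We use induction on $d(x,y)$. We may assume that $y\in\dom g$ and
$y\notin x^+\cup x^-$. Let $A$ be the set of $\varDelta'$-neighbors of $x$ in
$I(x,y)\cap\dom g$. It is nonempty, since $I(x,y)\cap\dom g$ is connected by
Lemma~\ref{lem:ineq}~(3). Increasing $s$, we may assume that
$s=\inf_{v\in A}(g(v)-g(x))/d(x,v)$. Let
\[
\varphi:=g-g(x)-s\,d(x,\cdot).
\]
By induction, $\varphi\geq0$ on $I(x,y)\setminus\{y\}$.
We must show that $\varphi(y)\geq0$.

Suppose first that some $v\in A$ is a $\varDelta'$-neighbor of $y$.
Up to reversing the orientation, (1) or (2) of Lemma~\ref{lem:ineq} applies with
$(z,u)=(x,y)$. All vertices in that inequality lie in $I(x,y)$.
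Both $d(x,\cdot)$ and $d(y,\cdot)$ satisfy the inequality, and their sum is
constant on $I(x,y)$. So both satisfy it with equality, and hence $\varphi$
satisfies it too.
In case (1), $t\neq y$ since $y\notin x^+$. Also $c_1\neq y$, since otherwise
$y\preceq x\preceq v$ would give $y\sqsubseteq x$.
In case (2), $a_i\preceq v\prec y$ for all $i$, and $b_1\neq y$ since
$x=a_1\sqsubseteq b_1$.
In either case we obtain $\varphi(y)\geq\lambda\varphi(y)$ for some
$\lambda\in[0,1)$. Thus $\varphi(y)\geq0$.

Suppose next that there is no such $v$. Given $\epsilon>0$, choose $v\in A$ with
$\varphi(v)<\epsilon$. Every $\varDelta'$-neighbor $u$ of $v$ in $I(v,y)$ lies in
$I(x,y)\setminus\{y\}$, and so
\[
g(u)-g(v)-s\,d(v,u)=\varphi(u)-\varphi(v)>-\epsilon\geq-\epsilon\,d(v,u).
\]
The induction hypothesis for $v$, $y$, and $s-\epsilon$ gives
$\varphi(y)\geq\varphi(v)-\epsilon\,d(v,y)\geq-\epsilon\,d(x,y)$.
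Let $\epsilon\to0$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:word}}
The first assertion follows by induction from Lemma~\ref{lem:geom}~(2) and the
next lemma. The second then follows from Theorem~\ref{thm:opt}.
\begin{Lem}\label{lem:step}
Let $z\in\dom g$ minimize $g$ over a convex set $C$, and let $v$ minimize $g$
over $z^\sigma$. Then $v$ minimizes $g$ over $C^\sigma$.
\end{Lem}
\begin{proof}
We may assume that $\sigma=+$. Since $C^+$ is convex, Lemma~\ref{lem:slope}
reduces the claim to $g(u)\geq g(v)$ for $u\in C^+$ with $u\sqsubseteq v$ or
$v\sqsubseteq u$. Note that $I(z,u)\subseteq C^+$.

Suppose that $u\sqsubseteq v$, and apply Lemma~\ref{lem:ineq}~(1).
The gate $p$ of $c_i$ in $C$ lies in $I(z,c_i)\subseteq I(z,u)$, and
$p\preceq c_i$ by Lemma~\ref{lem:geom}~(1). By minimality, $c_i=p\in C$.
Hence $g(c_i)\geq g(z)$ for all $i$, and $g(u)\geq g(t)\geq g(v)$.

Suppose that some $u\in v^+\cap C^+$ has $g(u)<g(v)$, and choose one closest to
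$v$. Then $u\notin z^+$. Apply Lemma~\ref{lem:ineq}~(2).
We claim that $a_i\in C$ for all $i$. We have $b_i\in[z,u]\subseteq C^+$, so the
gate $p$ of $b_i$ in $C$ satisfies $p\sqsubseteq b_i$. Let $a$ be a median of
$z,a_i,p$. Then
\[
a\in I(z,a_i)=[z,a_i],\qquad a\in I(a_i,p)\subseteq b_i^-,\qquad
a\in I(z,p)\subseteq C.
\]
Thus $[a,b_i]$ belongs to ${\cal J}$ and contains $[a_i,b_i]$.
By maximality $a_i=a\in C$, as claimed.
Therefore $g(a_i)\geq g(z)$, and $g(u)\geq\sum_i\lambda_ig(b_i)$.
By the choice of $u$, each $b_i\neq u$ has $g(b_i)\geq g(v)>g(u)$.
Moreover $b_1\neq u$, since $z=a_1\sqsubseteq b_1$. This is a contradiction.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:prox}}
Since $\varGamma$ may be infinite, we first secure the existence of certain minimizers.
\begin{Lem}\label{lem:attain}
For $z\in\dom g$, $y\in\varGamma$, and a sign $\sigma$, the function $g$ attains
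its minimum on $z^\sigma\cap I(z,y)$.
\end{Lem}
\begin{proof}
Let $\sigma=+$, and let $q$ be the gate of $y$ in $z^+$. Then
$z^+\cap I(z,y)=I(z,q)=[z,q]$. This is a lattice of finite rank on which $g$ is
submodular. Call $a\in[z,q]\cap\dom g$ {\em strict} if $g(a)<g(c)$ for all
$c\in[z,a]\setminus\{a\}$. If $a$ is strict and $c\in[z,q]\cap\dom g$, then
submodularity gives $g(c\vee a)\leq g(c)$, with strict inequality unless
$a\preceq c$. Applying this twice shows that the join of two strict elements is
strict. So there is a greatest strict element $a^*$. Every
$c\in[z,q]\cap\dom g$ has a strict element $c'\preceq c$ with $g(c')\leq g(c)$.
As $c'\preceq a^*$, we obtain $g(a^*)\leq g(c')\leq g(c)$.
\end{proof}

The next lemma concerns a vertex that is the unique minimizer on an interval.
An extremality notion in the same spirit is used in \cite{DK}.
\begin{Lem}\label{lem:key}
Let $C$ be convex. Suppose that $z\in C\cap\dom g$ minimizes $g$ over
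$C\cap I(z,y)$, and that $y$ is the unique minimizer of $g$ over $I(z,y)$.
Then $y\in C^w$ implies $y\in z^w$ for every word $w$, and $\dD(z,y)=\dD(C,y)$.
\end{Lem}
\begin{proof}
We prove the first claim by induction on the length of $w$. Replace $g$ by the
L-convex function $g+[I(z,y)]$, so that $z$ minimizes $g$ over $C$.
If $w$ is empty and $y\in C$, then $g(z)\leq g(y)$, and hence $z=y$.
Let $w=\sigma w'$ and $y\in C^w$. By Lemma~\ref{lem:attain}, $g$ has a minimizer
$v\in I(z,y)$ over $z^\sigma$. By Lemma~\ref{lem:step}, $v$ minimizes $g$ over
$C^\sigma$. Also $y$ is the unique minimizer over $I(v,y)\subseteq I(z,y)$.
Induction, applied to $C^\sigma$ and $v$, gives $y\in v^{w'}\subseteq z^w$.

Let $k:=\dD(C,y)$. By Lemma~\ref{lem:geom}~(3), $y\in C^w$ for all $w\in W_k$.
So $y\in z^w$ for all $w\in W_k$, that is, $\dD(z,y)\leq k$.
\end{proof}

We now prove Theorem~\ref{thm:prox}.

(1). Let $y\in\dom g$. Among the vertices $y'\in I(z,y)$ with $g(y')\leq g(y)$,
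choose one closest to $z$. It is the unique minimizer of $g$ over $I(z,y')$.
If $y\in C^w$, then $y'\in C^w$ by convexity, and $y'\in z^w$ by
Lemma~\ref{lem:key}. This proves the first equality.
If $y\in\opt g$ and $k:=\dD(C,y)$, then the same argument applies to all
$w\in W_k$. It gives $y'\in B_k(z)\cap\opt g$, which proves the second equality.

(2). Let $u\in C\cap\dom g$ and $\epsilon>0$. The L-convex function
$h:=g+\epsilon\,d(y,\cdot)$ has the unique minimizer $y$. Among the vertices
$z\in C$ with $h(z)\leq h(u)$, choose one closest to $y$. Then $z$ minimizes $h$
over $C\cap I(z,y)$. By Lemma~\ref{lem:key}, $\dD(z,y)=\dD(C,y)$.
Since $g(z)\leq g(u)+\epsilon\,d(y,u)$ and $\epsilon$ is arbitrary, (2) follows.

\subsubsection{Proof of Theorem~\ref{thm:bound} (1) and (3)}
Each update has $\dD$-length $1$, so $N\geq m$. If $m=0$, then $N=0$.
Let $m\geq1$, and suppose that SDA makes at least $2m$ updates. We show that
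\begin{equation}\label{eqn:phase}
\dD(x_{2m},\opt g)\leq m-1.
\end{equation}
Then induction gives $N\leq 2m+(m-1)m=m(m+1)$.
Let $w$ be the word of the first $2m$ updates, and fix $y\in\opt g$ with
$\dD(x_0,y)=m$.

Suppose that $w$ contains both signs. Then it contains $+-$ or $-+$, and so
$B_1(x_0)\subseteq x_0^w$. Hence $\dD(x_0^w,y)\leq m-1$.
By Theorem~\ref{thm:word}, $x_{2m}$ minimizes $g$ over the convex set $x_0^w$.
Theorem~\ref{thm:prox}~(1) now yields (\ref{eqn:phase}).

Otherwise we may assume that all signs of $w$ are $+$. The convex set
$C:={\cal F}_{x_0}^-$ contains $B_1(x_0)$, so $\dD(C,y)\leq m-1$.
Let $w'$ consist of $2m-1$ signs $+$ followed by one $-$.
Every $z\in C$ with $\dD(z,y)\leq m-1$ lies in $B_{2m-1}(x_0)$, and hence in
$x_0^{w'}$ by Lemma~\ref{lem:geom}~(4). Therefore
\[
\inf_C g\ \geq\ \inf_{x_0^{w'}}g\ =\ \inf_{x_{2m-1}^-}g\ \geq\ g(x_{2m}).
\]
The first inequality is Theorem~\ref{thm:prox}~(2). The equality follows from
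Theorems~\ref{thm:word} and \ref{thm:prox}~(1). The last inequality holds because
the $2m$th update is steepest. Since $C$ contains $x_{2m}^+\cup x_{2m}^-$,
Theorem~\ref{thm:opt} shows that $x_{2m}\in\opt g$.
This proves (\ref{eqn:phase}), and hence (1).

Now let $\varGamma$ be well-oriented. Then $X^{\sigma\sigma}=X^\sigma$, so the
directions of SDA alternate. Consider the two words of $W_m$ in which the blocks
$+-$ and $-+$ alternate. Merging equal consecutive signs turns them into the two
alternating words of length $m+1$. By Lemma~\ref{lem:geom}~(3), $x_0^w$ meets
$\opt g$ for both of these words $w$. Theorem~\ref{thm:word} gives $N\leq m+1$.
If $x_0$ minimizes $g$ over $x_0^\sigma$, then $x_0,x_0,x_1,x_2,\ldots$ is greedy
with an alternating word, and the same argument gives $N\leq m$.

\subsubsection{Proof of Theorem~\ref{thm:bound} (2)}
For $j=1,\ldots,m$, let $P_j$ be a string of Boolean lattices $Q_1,\ldots,Q_{2m}$,
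glued at single vertices as follows. The top and bottom of $Q_i$ are $c_{i-1}$
and $c_i$ in some order. We have $c_i\prec c_{i-1}$ if $i\leq m-j$, and
$c_{i-1}\prec c_i$ otherwise. The lattice $Q_i$ is a square if $m-j<i<m+j$, and
an edge otherwise. Then $P_j$ is an oriented modular graph.
Here $p\sqsubseteq q$ holds exactly when $p\preceq q$ within one $Q_i$, since a
cut vertex in the interior of an interval has no complement. On
$\varGamma:=\prod_{j=1}^m(P_j\times P_j)$ define
\[
g\big((a_j,b_j)_{j=1}^m\big):=\sum_{j=1}^m3^{j-1}d(a_j,b_j).
\]
This function is L-convex by L1 and L2. Start with $(a_j,b_j)=(c_0,c_{2m})$ for
all $j$. Moving all coordinates to $c_m$ shows that $\dD(x_0,\opt g)\leq m$.

Once the direction is fixed, the local problem splits over $j$. The table lists
the largest possible decrease of $d(a_j,b_j)$. Where a new state is shown, it is
the unique best one.
\begin{center}\small
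\begin{tabular}{l|l|l}
state $(a_j,b_j)$ & direction $+$ & direction $-$\\ \hline
waiting: $(c_s,c_{2m-s})$, $s<m-j$ & $0$, no change & $2$, to $(c_{s+1},c_{2m-s-1})$\\
active: $(c_s,c_{m+j})$, $m-j\leq s<m+j-1$ & $2$, to $(c_{s+1},c_{m+j})$ & $1$\\
last: $(c_{m+j-1},c_{m+j})$ & $1$, finishes & $1$, finishes\\
finished: $a_j=b_j$ & $0$, stays finished & $0$, stays finished
\end{tabular}
\end{center}
Say that {\em phase $j$} begins when the pairs with index $i>j$ are finished and
the pairs with index $i\leq j$ are at $(c_{m-j},c_{m+j})$.
Phase $m$ begins at $x_0$. In phase $j$ the pairs with $i<j$ are waiting.
While pair $j$ is active, direction $+$ decreases $g$ by $2\cdot3^{j-1}$, whereas
direction $-$ decreases it by
\[
3^{j-1}+2\sum_{i<j}3^{i-1}=2\cdot3^{j-1}-1.
\]
So SDA makes $2j-1$ updates in direction $+$, after which pair $j$ is in its last
state. Now direction $+$ gains only $3^{j-1}$. If $j>1$, then SDA chooses $-$,
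and phase $j-1$ begins. If $j=1$, then either direction reaches a minimizer.
Thus $N=\sum_{j=1}^m2j=m(m+1)$. By (1), this forces $\dD(x_0,\opt g)=m$.

\subsection{Section~\ref{sec:oracle}}
\subsubsection{Proof of Theorem~\ref{thm:lower}}
Let $r$ be the rank function of ${\cal L}^n$. For $z\in{\cal L}^n$ and an integer
$\theta\geq0$, define
\[
p(x):=r(x\wedge z),\qquad h(t):=\max\{0,t-\theta\},\qquad f_z(x):=r(x)-2h(p(x)).
\]
Clearly $|f_z|\leq r$. We claim that $f_z$ is submodular.
Fix $x,y$ with fractional join $U$, and let
$\delta(\varphi):=\varphi(x)+\varphi(y)-\varphi(x\wedge y)-\EE\varphi(U)$.
By L2, both $r=d(0,\cdot)$ and $r-2p=d(z,\cdot)-r(z)$ are submodular. Hence
\[
\delta(r)\geq2\max\{0,\delta(p)\}.
\]
Let $A:=p(x)+p(y)-p(x\wedge y)$. Since $p(x\wedge y)\leq\min\{p(x),p(y)\}$ and
$h$ is convex,
\[
h(p(x))+h(p(y))\leq h(p(x\wedge y))+h(A).
\]
Since $h$ is also nondecreasing and $1$-Lipschitz, Jensen's inequality gives
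\[
\EE h(p(U))\geq h(A-\delta(p))\geq h(A)-\max\{0,\delta(p)\}.
\]
So $\delta(h\circ p)\leq\max\{0,\delta(p)\}$, and $\delta(f_z)\geq0$, as claimed.
(For ${\cal S}_k^n$, the same computation with $U:=x\sqcup y$ verifies
$k$-submodularity directly.)

Let the coordinates of $z$ be independent copies of $Z$. By (\ref{eqn:hard}),
choose $\gamma$ with $\max_t\EE\,r(t\wedge Z)<\gamma<\frac12\EE\,r(Z)$, and let
$\theta:=\lfloor\gamma n\rfloor$. By Hoeffding's inequality there is $c>1$,
independent of $n$, such that for every fixed $x$,
\begin{equation}\label{eqn:tail}
\Pr[p(x)>\theta]\leq c^{-n},\qquad\Pr[r(z)\leq2\theta]\leq c^{-n}.
\end{equation}
For ${\cal S}_k$, take $Z$ uniform on the atoms and $\theta:=\lceil n/2\rceil-1$.
Then $r(z)=n>2\theta$. Also $p(x)$ is dominated by a binomial variable with
parameters $n$ and $1/k$, so that
\[
\Pr[p(x)\geq n/2]\leq(k-1)^{-n/2}\,\EE(k-1)^{p(x)}\leq\big(2\sqrt{k-1}/k\big)^n.
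\]
Thus (\ref{eqn:tail}) holds with the stated value of $c$.

Consider an algorithm making at most $q$ queries, and fix its random bits.
On the input $r$ it makes certain queries and returns a point.
These at most $q+1$ points do not depend on $z$. By (\ref{eqn:tail}), with
probability at least $1-(q+2)c^{-n}$ all of them satisfy $p\leq\theta$, and
$r(z)>2\theta$. In this event the algorithm behaves on $f_z$ exactly as on $r$,
and returns a point $x$ with $f_z(x)=r(x)\geq0$. But $f_z(z)=2\theta-r(z)<0$.
Averaging over the random bits, we obtain $(q+2)c^{-n}\geq2/3$.

\subsubsection{Proof of Theorem~\ref{thm:lattice}}
Let ${\cal K}$ be a finite lattice. For a chain
$C=(a=c_0\prec\cdots\prec c_k=b)$ and a function $f$ on $[a,b]$, define
\[
f_C(x):=\sum_{j=1}^k\big\{f((x\wedge c_j)\vee c_{j-1})-f(c_{j-1})\big\}
\qquad(x\in{\cal K}).
\]
If $f$ is defined and submodular on $[0,b]$, then summing the submodular
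inequalities for the pairs $x\wedge c_j$, $c_{j-1}$ gives
\begin{equation}\label{eqn:chain}
f_C(x)\leq f(x\wedge b)-f(x\wedge a).
\end{equation}
This is the standard uncrossing behind the greedy algorithm; compare
\cite{Kuivinen} for diamonds.

Fix a random element $X$ of ${\cal K}$. Let $V_{ab}(f)$ be the maximum of
$\EE f_C(X)$ over all chains $C$ from $a$ to $b$, with $V_{aa}(f):=0$.
Then $V_{ab}$ is subadditive and positively homogeneous in $f$, and is unchanged
by adding constants. Moreover $V_{ab}(f)\geq V_{ac}(f)+V_{cb}(f)$ for $c\in[a,b]$.
For $a\prec b$, let ${\cal H}_{ab}$ be the nonempty polytope of nondecreasing
submodular functions $h$ on $[a,b]$ with $h(a)=0$ and $h(b)=1$.
Define the {\em slope}
\[
s(a,b):=\min_{h\in{\cal H}_{ab}}\EE h((X\wedge b)\vee a)\ \in[0,1].
\]

\begin{Lem}\label{lem:s}
Let $a\prec b$.
\begin{description}
\item[{\rm (1)}] If $f$ is submodular on $[a,b]$ and is minimized at $a$, then
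$V_{ab}(f)\geq s(a,b)(f(b)-f(a))$.
\item[{\rm (2)}] $V_{ab}(h)=\EE h((X\wedge b)\vee a)$ for $h\in{\cal H}_{ab}$.
\item[{\rm (3)}] $s(c,b)\geq s(a,b)\geq\min\{s(a,c),s(c,b)\}$ for $a\prec c\prec b$.
\end{description}
\end{Lem}
\begin{proof}
(1). The function $f'(x):=\min_{y\in[x,b]}f(y)$ is nondecreasing and submodular.
It is at most $f$, and agrees with $f$ at $a$ and $b$. The chain $(a,b)$ gives
$V_{ab}(f)\geq\EE f'((X\wedge b)\vee a)-f'(a)$. The right side is at least
$s(a,b)(f(b)-f(a))$, by normalizing $f'$ if it is not constant.

(2). Since $h$ is nondecreasing, $x\mapsto h(x\vee a)$ is a submodular extension
of $h$ to $[0,b]$. By (\ref{eqn:chain}), $h_C(x)\leq h((x\wedge b)\vee a)$ for
every chain $C$ from $a$ to $b$. Equality holds for $C=(a,b)$.

(3). If $h\in{\cal H}_{cb}$, then $x\mapsto h(x\vee c)$ belongs to
${\cal H}_{ab}$ and has the same objective value. So $s(a,b)\leq s(c,b)$.
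If $h\in{\cal H}_{ab}$ attains $s(a,b)$, then (2) and (1) give
\[
s(a,b)=V_{ab}(h)\geq V_{ac}(h)+V_{cb}(h)\geq s(a,c)h(c)+s(c,b)(1-h(c)).\qedhere
\]
\end{proof}

Call $[a,b]$ {\em semistable} if $a\prec b$ and $s(a,c)\leq s(a,b)$ whenever
$a\prec c\preceq b$. Every interval $[a,b]$ has a chain
$a=c_0\prec\cdots\prec c_k=b$ whose steps $[c_{j-1},c_j]$ are semistable and have
strictly decreasing slopes. Indeed, let $c_j$ be maximal among the maximizers of
$s(c_{j-1},\cdot)$ on $[c_{j-1},b]\setminus\{c_{j-1}\}$.
If $s(c_j,c_{j+1})\geq s(c_{j-1},c_j)$, then Lemma~\ref{lem:s}~(3) shows that
$c_{j+1}$ is also a maximizer, a contradiction.
We call such a chain a {\em slope chain}.

\begin{Lem}\label{lem:semistable}
If $[a,b]$ is semistable, then $V_{ab}(f)\geq s(a,b)(f(b)-f(a))$ for every
submodular function $f:[a,b]\to\RR$.
\end{Lem}
\begin{proof}
We use induction on $|[a,b]|$. Let $s:=s(a,b)$, and normalize $f(a)=0$.

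Suppose first that $f$ has a minimizer $z\neq b$. We claim that
$V_{az}(f)\geq s f(z)$. This is trivial if $z=a$. Otherwise take a slope chain
$c_0,\ldots,c_k$ of $[a,z]$, with slopes $s_1>\cdots>s_k$, and let $s_{k+1}:=0$.
By semistability $s_1\leq s$. By induction, and since $f(z)\leq0$,
\[
V_{az}(f)\geq\sum_{j=1}^ks_j\big(f(c_j)-f(c_{j-1})\big)
=\sum_{j=1}^k(s_j-s_{j+1})f(c_j)\geq s_1f(z)\geq sf(z).
\]
By Lemma~\ref{lem:s}~(1) and (3), $V_{zb}(f)\geq s(f(b)-f(z))$.
Adding the two estimates gives $V_{ab}(f)\geq sf(b)$.

Suppose next that $b$ is the only minimizer, so that $\lambda:=-f(b)>0$.
Let $h\in{\cal H}_{ab}$ attain $s$. The submodular function $f+\lambda h$
vanishes at both $a$ and $b$, and so has a minimizer other than $b$.
By the first case and Lemma~\ref{lem:s}~(2),
\[
0\leq V_{ab}(f+\lambda h)\leq V_{ab}(f)+\lambda s.
\]
This is the required inequality.
\end{proof}

We now turn to ${\cal L}:={\cal L}_1\times\cdots\times{\cal L}_n$.
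Let ${\cal U}$ be the set of functions $f(0)+f_C$, where $C$ runs over the chains
from the bottom to the top of ${\cal L}$ in which consecutive elements differ in
one coordinate. By (\ref{eqn:chain}), every $u\in{\cal U}$ satisfies $u\leq f$.
Each term of $f_C(x)$ depends on one coordinate of $x$ only. Hence
$u(x)=f(0)+\sum_iu_i(x_i)$ with integers $|u_i(x_i)|\leq2M|{\cal L}_i|$.
For a tuple $\mu=(\mu_i)$ of probability distributions on the ${\cal L}_i$, let
\[
\langle\mu,u\rangle:=f(0)+\sum_i\sum_{a\in{\cal L}_i}\mu_i(a)u_i(a).
\]

\begin{Lem}\label{lem:sep}
Given a rational $\mu$, one can find in oracle-polynomial time $u\in{\cal U}$ and
$T\in{\cal L}$ with $\langle\mu,u\rangle\geq f(T)$.
\end{Lem}
\begin{proof}
For each $i$, compute a slope chain of ${\cal L}_i$ with respect to $\mu_i$.
This takes polynomial time, since each slope is the value of a linear program
with $O(|{\cal L}_i|^2)$ constraints. Sort the steps of all $n$ chains by
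nonincreasing slope, which respects the order within each chain.
Performing the steps in this order gives a chain $T_0\prec\cdots\prec T_l$ from
the bottom to the top of ${\cal L}$, with slopes $s_1\geq\cdots\geq s_l$.
Let $s_0:=1$ and $s_{l+1}:=0$.

Each $[T_{j-1},T_j]$ is a copy of a semistable interval $[a,b]$ of one factor
${\cal L}_i$. Query $f$ on this copy, and regard the result as a submodular
function on $[a,b]$. A chain attaining $V_{ab}$ for this function is found by a
longest path computation in the acyclic graph of comparable pairs of $[a,b]$.
Concatenate these chains into a chain $C$ of ${\cal L}$, and let $u:=f(0)+f_C$.
By Lemma~\ref{lem:semistable},
\[
\langle\mu,u\rangle\geq f(T_0)+\sum_{j=1}^ls_j\big(f(T_j)-f(T_{j-1})\big)
=\sum_{j=0}^l(s_j-s_{j+1})f(T_j)\geq\min_jf(T_j).
\]
Let $T$ be a best element among the $T_j$.
\end{proof}

By binary search it suffices, given an integer $\beta\in[-M,M]$, to find $T$ with
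$f(T)\leq\beta$ or to certify that there is none.
Let $P_\beta$ be the polytope of tuples $\mu$ of distributions such that
$\langle\mu,u\rangle\leq\beta$ for all $u\in{\cal U}$. Its defining inequalities
have polynomial encoding length. If $f(x)\leq\beta$, then the tuple of point
masses at the $x_i$ belongs to $P_\beta$.

We use the following result \cite[Theorem 6.4.1]{GLS}. Given a separation oracle
for a rational polyhedron, and a bound on the encoding length of its defining
inequalities, one can in oracle-polynomial time find a point in it or conclude
that it is empty. Run this algorithm on $P_\beta$. If a queried point $\mu$ is
not a tuple of distributions, return a violated constraint. Otherwise apply
Lemma~\ref{lem:sep}. If $f(T)\leq\beta$, we are done. If not, then
$\langle\mu,u\rangle>\beta$, and $u$ separates $\mu$ from $P_\beta$.

Suppose that the algorithm runs to completion. If it finds $P_\beta$ empty, then
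$\min f>\beta$. If it returns $\mu\in P_\beta$, then one more application of
Lemma~\ref{lem:sep} gives $f(T)\leq\langle\mu,u\rangle\leq\beta$.
This completes the proof of Theorem~\ref{thm:lattice}.

\end{document}
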